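\documentclass[a4paper]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{algorithm,algpseudocode,xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\WS}{\textsc{WalkSAT}\xspace}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{Reaching the Shattering Threshold of Random $k$-SAT with WalkSAT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The WalkSAT heuristic of Selman, Kautz and Cohen is a standard local search method for satisfiability. It selects a violated clause and, if possible, flips a variable of that clause without violating any other clause. When this is impossible, it makes either a greedy or a random flip. Rigorous analyses on random $k$-SAT have dealt with a simplified version in which every flip is random, and the best published guarantee is for clause density $2^k/(25k)$.

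We analyze the heuristic itself. For large $k$ and any fixed positive noise, we prove that it finds a satisfying assignment in a linear number of flips up to density $(2^k/k)(\ln k-3\ln\ln k)$, and we determine this number asymptotically. To first order, this is the density at which the solution space shatters, and it matches the best published guarantee for any polynomial-time algorithm. The proof shows that the clauses at which the search stalls form small blocks, on which the random flips act independently.
\end{abstract}

\section{Introduction}

Local search is one of the main practical tools for finding satisfying assignments of CNF formulas. Its best-known representative is \WS, introduced by Selman, Kautz and Cohen~\cite{SKC} (see also~\cite{MSK}). Given an assignment, the \emph{break count} of a variable is the number of satisfied clauses that flipping it would violate. The variable is \emph{free} if this number is zero.

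\begin{algorithm}[H]
\caption{\WS}\label{alg:ws}
\begin{algorithmic}[1]
\State \textbf{Input:} a $k$-CNF formula and a noise parameter $p\in[0,1]$
\State Start from a uniformly random assignment $x^0$
\While{some clause is violated}
  \State Select a violated clause $c$ uniformly at random
  \If{$c$ contains a free variable}
    \State (Free move) Flip a uniformly random free variable of $c$
  \Else \Comment{the search \emph{stalls} on $c$}
    \State (Random flip) With probability $p$, flip a uniformly random variable of $c$
    \State (Greedy flip) Otherwise, flip a random variable of $c$ among those of least break count
  \EndIf
\EndWhile
\State Return the current assignment
\end{algorithmic}
\end{algorithm}

The usual benchmark is the random formula $\Phi_k(n,m)$. It has $n$ variables and $m$ independent clauses, each consisting of $k$ distinct random variables with random signs. For $k=3$ and suitable noise, experiments indicate that \WS runs in linear time up to a density $m/n$ of about $4.2$~\cite{SAO}; see~\cite{Alava} for related heuristics and larger $k$.

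For large $k$, the formula is satisfiable up to density $(1+o_k(1))2^k\ln2$~\cite{AP}, but its set of solutions shatters into small, well-separated pieces above density $(1+o_k(1))2^k\ln k/k$~\cite{ACO}. Coja-Oghlan's algorithm \textsc{Fix}~\cite{Fix}, which was designed for this distribution, works up to $(1-o_k(1))2^k\ln k/k$. This remains the reference bound for polynomial-time search (see, e.g.,~\cite{HLY}). Low-degree algorithms are known to fail at about $4.911$ times this density~\cite{BH}.

Much less has been proved about local search. The existing analyses concern the \emph{pure random walk} of Papadimitriou~\cite{Pap} and Sch\"oning~\cite{Sch}, which also goes by the name Walksat but ignores break counts and always makes a random flip. See~\cite{Ber,ABS} for $k=2,3$. For large $k$, this walk was shown to succeed at densities of order $2^k/k^2$ in~\cite{CFFKV}, and then up to $2^k/(25k)$ by Coja-Oghlan and Frieze~\cite{CF}. It needs exponential time above a constant times $2^k\ln^2k/k$~\cite{CHH}, and non-rigorous calculations place its limit at $(1+o_k(1))2^k/k$~\cite{SM}. These works leave open whether the heuristic used in practice does better, and in particular whether it reaches the shattering threshold.

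\section{Our contributions}\label{sec:contrib}

We show that it does. Throughout, we measure the density by $\rho:=km/(2^kn)$.

\paragraph{Performance of \WS on random formulas.}

\begin{theorem}\label{thm:main}
There is a constant $k_0$ such that the following holds for all $k\ge k_0$ and $p\in[1/k,1]$. If
\begin{equation}\label{eq:density}
\frac mn\le\frac{2^k}{k}\,(\ln k-3\ln\ln k),
\end{equation}
then with high probability \WS returns a satisfying assignment of $\Phi_k(n,m)$, and its number of iterations is
\[
\frac nk\Big(\ln(1+\rho)+O\big(\tfrac{\ln^3k}{k}\big)\Big).
\]
\end{theorem}

The density in \eqref{eq:density} exceeds both the bound of~\cite{CF} and the predicted limit of the pure random walk by a factor of order $\ln k$. The noise needs no tuning. On the other hand, the constant $k_0$ is very large, so the theorem does not explain the experiments for small $k$. We also do not prove that \WS fails above the shattering threshold.

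The closest earlier algorithmic result is~\cite{Fix}. The first phase of \textsc{Fix} also looks for variables that can be flipped safely. It leaves some clauses violated, and two further phases, the last of which computes a matching, repair them. \WS has only its random flips for this purpose, and it cannot do without them.

\begin{remark}
Take the clauses $a\vee b_2\vee\dots\vee b_k$ and $\neg a\vee d_2\vee\dots\vee d_k$. For each variable $v$ among the $b_i$ and $d_i$, add two clauses, each consisting of $\neg v$ and $k-1$ new unnegated variables. Start with all variables false. Then $a$ has break count $1$, while every $b_i$ and $d_i$ has break count $2$, and this remains so after $a$ is flipped. With $p=0$ the algorithm therefore flips $a$ forever. This formula is a tree. At any fixed positive density, the standard second moment count of tree components shows that $\Phi_k(n,m)$ has such a component, signed in this way relative to $x^0$, with high probability. So Theorem~\ref{thm:main} fails for $p=0$.
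\end{remark}

\paragraph{Random flips act on each block separately.}
Our starting point is an idea of Dey, Iroume, Molinaro and Salvagnin~\cite{DIMS} from mixed-binary programming. When the Feasibility Pump heuristic stalls, they flip random variables of a minimal certificate of infeasibility. If the instance is a product of blocks, each such step concerns a single block, and a short run of lucky steps, in the sense of~\cite{Pap,Sch}, finishes that block. The resulting time bound is a \emph{sum} of terms exponential in the block sizes, although the algorithm is never told what the blocks are.

A random formula of density \eqref{eq:density} is in general far from being a product. We therefore apply the idea to blocks that are defined by the execution.

\begin{definition}
A set of clauses is \emph{connected} if its clause--variable incidence graph is connected. It is \emph{thin} if, in addition, this graph has at most one cycle. A clause is \emph{stalled} if the search stalls on it at least once. The \emph{blocks} of an execution are the maximal connected sets of stalled clauses.
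\end{definition}

The next statement is our counterpart of the bound in~\cite{DIMS}. It holds for every formula.

\begin{theorem}\label{thm:block}
Fix a formula with $k\ge4$ distinct variables in each clause, a starting assignment, a limit on the number of iterations, and $p\ge1/k$. Let $K_1,\dots,K_y$ be disjoint thin sets of $s$ clauses each, and let $j$ be a positive integer. The probability that every $K_i$ is a block and receives more than $2sj$ stalls is at most $\exp(-yj\,k^{-4s})$.
\end{theorem}

\paragraph{The blocks of a random formula are small.}
A block of $s$ clauses thus costs about $k^{4s}$ stalls. The main probabilistic step is to show that the number of such blocks decays much faster than this cost grows. Let
\[
N:=\lfloor n\ln k/k\rfloor .
\]

\begin{theorem}\label{thm:small}
Under the assumptions of Theorem~\ref{thm:main}, run \WS for at most $N$ iterations. With high probability all blocks are thin and, for every $s\ge1$, at most $nk^{-99s}$ of them have $s$ clauses.
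\end{theorem}

Leaving only small components after a random phase is a strategy that goes back to Beck~\cite{Beck}. Here there are no phases: free moves and stalls are interleaved, and a single flip can change the break counts of more than $k$ other variables.

Theorem~\ref{thm:block} is proved in Section~\ref{sec:block} and Theorem~\ref{thm:small} in Section~\ref{sec:small}. Section~\ref{sec:time} combines them. Two routine estimates are placed in the appendix.

\medskip
\noindent\textbf{Notation.} We write $[n]=\{1,\dots,n\}$. ``With high probability'' (w.h.p.) refers to $n\to\infty$ with $k$ fixed. We assume that $k$ is large and that $n$ is large in terms of $k$. Constants in $O(\cdot)$ are absolute. Clauses are identified by their indices, and a \emph{position} is one of the $k$ places for a literal in a clause.

\section{Random flips on thin blocks}\label{sec:block}

In~\cite{Pap,Sch,DIMS}, progress is measured by the Hamming distance to a fixed solution. This measure is not suitable for \WS, because free moves are compulsory and may increase the distance. We use a weighted count of violated clauses instead, which a free move never increases. Weights built by peeling a sparse formula also appear in~\cite{ABS}, where they are placed on variables.

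\subsection{Exit variables}

\begin{lemma}\label{lem:exit}
Let $K$ be a thin set of $s$ clauses, each with $k\ge4$ distinct variables. One can choose a variable $e(c)$ of each $c\in K$, and positive integers $w(c)$, such that
\[
w(c)=1+\sum_{c'\in K\setminus\{c\}:\ e(c)\text{ occurs in }c'}w(c')
\qquad\text{and}\qquad \sum_{c\in K}w(c)\le 2s .
\]
\end{lemma}

\begin{proof}
Let $R$ be the cycle of the incidence graph, or a single clause if there is no cycle. Deleting the edges of $R$ leaves a forest in which each tree contains exactly one vertex of $R$. Root the trees at these vertices. Every clause $c$ has at least $k-2$ child variables. If $v$ is one of them, the other clauses of $K$ containing $v$ are exactly the children of $v$.

Working upwards from the leaves, let $e(c)$ be a child variable of $c$ whose children have the least total weight, and define $w(c)$ by the displayed formula. Then $w(c)-1$ is at most $1/(k-2)$ times the total weight of the grandchildren of $c$. Each clause is a grandchild of at most one clause. Summing over $c$ gives $\sum w(c)\le s+\frac12\sum w(c)$.
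\end{proof}

\subsection{Number of stalls in a block: Proof of Theorem~\ref{thm:block}}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
Apply Lemma~\ref{lem:exit} to each $K_i$, and call a stall on $c\in K_i$ \emph{lucky} if it flips $e(c)$. Whatever the past, a stall is lucky with probability at least $p/k\ge k^{-2}$. So we can run the algorithm using independent Bernoulli variables $\beta_{i,t}$ of mean $k^{-2}$, in such a way that the $t$-th stall on $K_i$ is lucky whenever $\beta_{i,t}=1$.

Consider an execution in which $K_i$ is a block, and let $\Psi\in[0,2s]$ be the total weight of the currently violated clauses of $K_i$. A free move violates no new clause. A stall outside $K_i$ flips a variable that does not occur in $K_i$, since $K_i$ is a block. Hence $\Psi$ can increase only at a stall on $K_i$.

A lucky stall on $c$ satisfies $c$ and can violate only clauses containing $e(c)$, so it decreases $\Psi$ by at least $1$. After $2s$ consecutive lucky stalls on $K_i$ we have $\Psi=0$, and no further stall on $K_i$ can occur.

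Now cut $\beta_{i,1},\dots,\beta_{i,2sj}$ into $j$ groups of length $2s$. If $K_i$ is a block with more than $2sj$ stalls, then no group consists only of ones. The probability that this holds for all $i$ is $(1-k^{-4s})^{yj}\le\exp(-yjk^{-4s})$.
\end{proof}

\section{Blocks of a random formula}\label{sec:small}

From now on we fix $x^0$, assume \eqref{eq:density}, and stop the algorithm after at most $N$ iterations. A clause is \emph{active} if it is violated by some assignment of this execution, the first and the last included.

It is convenient to let all $km$ literals be independent and uniform. Call the formula \emph{simple} if no clause repeats a variable. This event has probability bounded away from zero for fixed $k$, and conditioning on it gives $\Phi_k(n,m)$. It therefore suffices to bound the probability that the formula is simple and a desired conclusion fails, and we read ``w.h.p.''\ in this sense.

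To define the algorithm on all formulas, let the break count of $v$ be the number of clauses that have exactly one true position, with $v$ in that position. Call a position free if its variable is free, and let the algorithm pick positions in place of variables. Nothing changes for simple formulas.

The proof of Theorem~\ref{thm:small} has three steps.
\begin{enumerate}
\item We single out certain stalled clauses, called seeds, and show that a cluster of stalled clauses with at most one cycle consists at least half of seeds.
\item We show that prescribed clauses are very unlikely to be seeds, even if we also prescribe how they overlap.
\item We take a union bound over the possible shapes of a cluster.
\end{enumerate}

\subsection{Seeds and clusters}

\begin{definition}
A stalled clause $c$ is a \emph{seed} if the iterations that selected $c$ before its first stall picked at most two distinct positions. Two stalled clauses are \emph{close} if some active clause, possibly one of the two, shares a variable with each of them. A \emph{cluster} is a connected component of the closeness graph.
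\end{definition}

Each block lies within a cluster. For the rest of this subsection the formula is simple.

Let $c$ be a stalled clause that is not a seed, and suppose it first stalls at iteration $t$. Choose three distinct variables that were flipped in earlier iterations on $c$. Let $v$ be one of them, flipped at iteration $t_1$. Since $c$ is violated again at iteration $t$, the next flip of $v$ takes place at an iteration $t_2<t$. That iteration selects a clause $b\neq c$ containing $v$ with the opposite sign.

The clause $b$ was satisfied just before iteration $t_1$, so it became violated at an iteration in $[t_1,t_2)$. This iteration was a stall, on a clause $c'\ne b$ that shares a variable $v'$ with $b$. Also $c'\ne c$, because $c$ had not yet stalled. We call $c'$ a \emph{parent} of $c$. It is close to $c$, and its first stall precedes that of $c$. The incidence graph contains the \emph{parent path} $c,v,b,v',c'$, which we shorten to $c,v,c'$ if $v'=v$.

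In this way we fix three parent paths from $c$ with distinct first edges. The three parents need not be distinct. Call a nonempty set of stalled clauses \emph{complete} if it is connected under closeness and contains the parents of all its non-seed members. Every cluster is complete.

\begin{lemma}\label{lem:witness}
Let $F$ be a complete set of $s$ clauses. There is a connected set $Q\supseteq F$ of at most $5s$ active clauses, each sharing a variable with a member of $F$, with the following property: if $Q$ is thin, then $F$ contains at least $s/2$ seeds.
\end{lemma}

\begin{proof}
If $s=1$, the only clause of $F$ is a seed and we take $Q=F$. Otherwise take a spanning tree of the closeness graph on $F$. Realize each of its $s-1$ edges by a path in the incidence graph with at most one interior clause, which is active. Let $H$ be the union of these paths and of the at most $3s$ parent paths starting in $F$. Let $Q$ be the set of clauses of $H$. Only the last property needs an argument.

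In $H$, every vertex outside $F$ has degree at least $2$. The non-seeds of $F$ have degree at least $3$, and its seeds have degree at least $1$. If $Q$ is thin, then $H$ has no more edges than vertices, so its average degree is at most $2$. Hence $F$ has at least as many seeds as non-seeds.
\end{proof}

To exclude large clusters we use an intermediate-size argument of the kind introduced in~\cite{AL}.

\begin{lemma}\label{lem:medium}
Let $s\ge1$. If some cluster has more than $s$ clauses, then some complete set $F$ satisfies $s<|F|\le3s+1$.
\end{lemma}

\begin{proof}
Take a smallest complete set $F_0$ with more than $s$ clauses, and let $c$ be the member whose first stall is latest. Then $c$ is not a parent of any member. So the components of $F_0\setminus\{c\}$ under closeness are complete, and each has at most $s$ clauses. Start with $c$ and the at most three components containing its parents. Add further components one at a time until the size exceeds $s$. The resulting set is complete and has at most $3s+1$ clauses.
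\end{proof}

\subsection{Seeds are rare}

Let $\cE$ be the event that every assignment within Hamming distance $N$ of $x^0$ has at least $n\ln^3k/(2k)$ free variables. A fixed variable is free with probability about $e^{-\rho}\ge\ln^3k/k$, and a union bound gives the following (see Appendix~\ref{app:free}).

\begin{lemma}\label{lem:free}
The event $\cE$ has probability $1-o(1)$.
\end{lemma}

The next lemma contains everything we need about the dependence between the formula and the execution.

\begin{lemma}\label{lem:key}
Let $Q'\subseteq Q\subseteq[m]$, and let $\Pi$ be a set of positions of clauses in $Q$. Conditionally on any choice of the variables in the positions of $\Pi$,
\[
\Pr\big(\cE\text{ holds, all clauses of $Q$ are active, all clauses of $Q'$ are seeds}\big)
\le 4^{|\Pi|}\,(k^32^{-k})^{|Q|}\,k^{-400|Q'|}.
\]
\end{lemma}

\begin{proof}
We generate the formula during the execution. As in~\cite{CF}, all occurrences of a variable are revealed when it is first flipped. We also reveal enough to know every break count, but we usually inspect only a small part of the selected clause.

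\medskip\noindent\textbf{Step 1: The simulation.}
Let $J=\lceil\ln k\rceil$ and $\ell=\lfloor k/(4J)\rfloor$. Sample the following \emph{static data} independently:
\begin{itemize}
\item for each position, its truth value under $x^0$, which is a fair bit;
\item for each position outside $\Pi$, a uniform \emph{label} in $[n]$;
\item for each clause $c$ and each $j\ge1$, a list $L_{c,j}$ of $\ell$ independent uniform positions of $c$.
\end{itemize}
A position is \emph{hidden} until it receives a variable. Initially all positions outside $\Pi$ are hidden. To \emph{draw} a hidden position means to give it an independent uniform variable among those never flipped so far. A hidden position keeps its initial truth value, so the violated clauses are always known. An iteration proceeds as follows.
\begin{enumerate}
\item[(R1)] Draw every hidden position that is the only true position of its clause. All break counts are now determined.
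\item[(R2)] Select a violated clause $c$, say for the $j$-th time, and draw the hidden positions on $L_{c,j}$. If the list contains a free position, pick the first one. Otherwise draw the rest of $c$ and pick a position as Algorithm~\ref{alg:ws} prescribes.
\item[(R3)] Flip the variable in the picked position. If this is its first flip and it is the $i$-th distinct variable flipped, give it to all hidden positions with label $i$.
\end{enumerate}
When the execution ends, draw all remaining positions.

This produces the correct joint law of the formula and the execution. Indeed, the first free position on a uniform list is uniform among the free positions of the clause. Moreover, suppose that $i$ distinct variables have been flipped, and condition on the information revealed so far. In the original process, the variables of the hidden positions are independent and uniform among the other $n-i$ variables. In the simulation, their labels are independent and uniform in $\{i+1,\dots,n\}$. In both processes, therefore, the next new variable occupies each hidden position independently with probability $1/(n-i)$, and a drawn position receives a uniform unflipped variable.

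\medskip\noindent\textbf{Step 2: Active clauses.}
Let $\pi_c$ be the number of positions of $c$ in $\Pi$. Call a position outside $\Pi$ \emph{low} if its label is at most $N$. Call $c$ \emph{eligible} if all but at most one of its initially true positions outside $\Pi$ are low.

Every active clause is eligible. To see this, note that its initially true positions must all have received variables by the time it is violated. Rule (R2) draws only false positions. Rule (R1) draws at most one position of $c$, because afterwards $c$ has no hidden true position. The others receive their variables by (R3), so they are low.

Put $\nu=N/n\le\ln k/k$. A position outside $\Pi$ is initially false or low with probability $(1+\nu)/2$. Summing over the exceptional position gives
\begin{equation}\label{eq:elig}
\Pr(c\text{ is eligible})\le k\Big(\frac{1+\nu}{2}\Big)^{k-\pi_c-1}\le 2k^2\,2^{\pi_c-k}.
\end{equation}
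Giving weight $2$ to each low position and applying Markov's inequality, we get in the same way
\begin{equation}\label{eq:low}
\Pr(c\text{ is eligible and has more than $\sqrt k$ low positions})
\le k\,2^{1-\sqrt k}\Big(\frac{1+3\nu}{2}\Big)^{k-\pi_c-1}\le 4k^42^{-\sqrt k}\,2^{\pi_c-k}.
\end{equation}

\medskip\noindent\textbf{Step 3: Seeds.}
Call $c$ \emph{regular} if
\begin{enumerate}
\item[(a)] it has at most $\sqrt k$ low positions;
\item[(b)] every position appears on fewer than $J/2$ of the lists $L_{c,1},\dots,L_{c,J}$;
\item[(c)] each of these lists contains at least $\ell/2$ distinct positions that are on no earlier list.
\end{enumerate}
Condition (b) fails with probability at most $k2^J(\ell/k)^{J/2}\le kJ^{-J/2}$. Each entry of these lists repeats an earlier entry with conditional probability at most $J\ell/k\le1/4$. By the Azuma--Hoeffding inequality, (c) fails with probability at most $Je^{-\ell/8}$. Conditions (b) and (c) are independent of eligibility.

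Suppose that $\cE$ holds and that $c$ is a regular seed with $\pi_c<\sqrt k$. We claim that for some $j\le J$, the $j$-th selection of $c$ finds no free position on its list. Otherwise the first stall on $c$ comes after $J$ selections, each of which picks a position from its own list. By (b) these picks include three distinct positions, so $c$ is not a seed.

Take the least such $j$. Earlier selections of $c$ drew only positions on their own lists. So at least $\ell/2-2\sqrt k-1\ge\ell/3$ positions of $L_{c,j}$ are still hidden at the $j$-th selection. Since $\cE$ holds, at least $n\ln^3k/(2k)-N\ge n\ln^3k/(4k)$ variables are both free and never flipped at that moment.

Say that $(c,j)$ \emph{misses} if the $j$-th selection of $c$ takes place, these two lower bounds hold, and no position drawn from the list is free. The two bounds can be checked before the draws. Hence, given the static data and the past, the probability of a miss is at most
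\[
\Big(1-\frac{\ln^3k}{4k}\Big)^{\ell/3}\le\theta:=\exp(-\ln^2k/60).
\]
Different pairs $(c,j)$ are tested in different iterations. Given the static data, any $h$ prescribed pairs therefore all miss with probability at most $\theta^h$. Summing over the choices of $j$, any $h$ prescribed clauses all have a miss among their first $J$ selections with probability at most $(J\theta)^h$.

\medskip\noindent\textbf{Step 4: Conclusion.}
For $c\in Q$, put $f_c=0$ if $c$ is not eligible. Put $f_c=J\theta$ if $c$ is an eligible, regular member of $Q'$ with $\pi_c<\sqrt k$. Put $f_c=1$ otherwise. Given the static data, the event in the lemma has probability at most $\prod_{c\in Q}f_c$. The $f_c$ are independent, so it suffices to bound their means.

By \eqref{eq:elig}, we always have $\mathbb Ef_c\le 2^{\pi_c}k^32^{-k}$. This is enough when $c\notin Q'$. It is also enough when $\pi_c\ge\sqrt k$, because then $2^{\pi_c}\le4^{\pi_c}k^{-400}$. In the remaining case, \eqref{eq:elig} and \eqref{eq:low} give
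\[
\mathbb Ef_c\le 2^{\pi_c-k}\Big(4k^42^{-\sqrt k}+2k^2\big(kJ^{-J/2}+Je^{-\ell/8}+J\theta\big)\Big)\le 2^{\pi_c-k}k^{-400},
\]
since each term in the parentheses decays faster than every power of $k$.
\end{proof}

\subsection{Counting clusters: Proof of Theorem~\ref{thm:small}}

A \emph{pattern} is a set $Q$ of $q$ clauses together with $q-1$ pairs of positions that, viewed as edges between clauses, form a spanning tree of $Q$. It \emph{occurs} if the two positions of each pair carry the same variable. This has probability $n^{1-q}$, and patterns on disjoint sets of clauses occur independently. Every connected set of clauses supports an occurring pattern. There are at most $\binom mq q^{q-2}k^{2(q-1)}\le(ek^2m)^q$ patterns on $q$ clauses. Since $e\rho\le k$,
\begin{equation}\label{eq:patterns}
\sum_{\text{patterns on $q$ clauses}}\Pr(\text{the pattern occurs})\le n\,(k^22^k)^q .
\end{equation}

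\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $s^*=\lfloor\ln n/(150\ln k)\rfloor$. By Lemma~\ref{lem:free} we may intersect every event below with $\cE$.

\paragraph{Claim 1.} W.h.p.\ every connected set of at most $20s^*$ active clauses is thin.

\smallskip
If a connected set of $q$ clauses is not thin, its incidence graph has more edges than vertices. Its $kq$ positions then carry at most $kq-q-1$ distinct variables. So an occurring pattern on the set can be extended by two more pairs with equal variables, in such a way that all $q+1$ pairs form a forest on the positions. There are at most $(kq)^4$ choices for the two pairs, and they contribute a factor $n^{-2}$ to the probability.

Apply Lemma~\ref{lem:key} with $Q'=\emptyset$ and with $\Pi$ the at most $2q+2$ positions in the pairs. By \eqref{eq:patterns}, the claim fails with probability at most
\[
\sum_{q\le20s^*}n(k^22^k)^q\cdot\frac{(kq)^4}{n^2}\cdot4^{2q+2}(k^32^{-k})^q
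\le\frac1n\sum_{q\le20s^*}(kq)^4k^{6q}.
\]
This tends to zero, because $k^{120s^*}\le n^{4/5}$.

\medskip
Call a connected set of at most $5s$ active clauses an \emph{$s$-witness} if it contains at least $s/2$ seeds.

\paragraph{Claim 2.} For all $r,s\ge1$, the probability that $\cE$ holds and there are $r$ disjoint $s$-witnesses is at most $(nk^{-160s})^r/r!$.

\smallskip
For $r=1$, sum over the patterns on $q\le5s$ clauses and over the at most $2^q$ choices of a set $Q'$ of at least $s/2$ of these clauses. Lemma~\ref{lem:key} and \eqref{eq:patterns} give the bound
\[
\sum_{q\le5s}n(k^22^k)^q\cdot2^q\cdot4^{2q}(k^32^{-k})^q\,k^{-200s}\le nk^{-200s}\sum_{q\le5s}k^{6q}\le nk^{-160s}.
\]
Both the probability of occurrence and the bound of Lemma~\ref{lem:key} are multiplicative over disjoint sets of clauses. Summing over unordered $r$-tuples proves the claim.

\medskip
Assume now that the conclusion of Claim 1 holds. If some cluster has more than $s^*$ clauses, Lemmas~\ref{lem:medium} and~\ref{lem:witness} give an $s$-witness with $s^*<s\le3s^*+1$; here we use $5(3s^*+1)\le20s^*$. By Claim 2, this has probability at most $\sum_{s>s^*}nk^{-160s}=o(1)$. So w.h.p.\ all clusters have at most $s^*$ clauses, and by Claim 1 all blocks are thin.

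By Lemma~\ref{lem:witness}, each cluster of size $s\le s^*$ gives an $s$-witness. Witnesses of different clusters are disjoint, since a common clause would make two members of these clusters close. Let $r_s=\lfloor nk^{-100s}\rfloor+1$. By Claim 2, the probability that for some $s$ there are $r_s$ disjoint $s$-witnesses is at most
\[
\sum_{s\ge1}\big(ek^{-60s}\big)^{r_s}.
\]
Each term tends to zero as $n\to\infty$ and is at most $ek^{-60s}$, so the sum tends to zero. Thus w.h.p.\ there are at most $nk^{-100s}$ clusters of each size $s$. The number of blocks of size $s$ is then at most $\sum_{s'\ge s}s'nk^{-100s'}\le nk^{-99s}$.
\end{proof}

\section{Running time of \WS: Proof of Theorem~\ref{thm:main}}\label{sec:time}

Only a stall can turn a satisfied clause into a violated one. To bound the total damage, we control the number $t_K$ of stalls on each block $K$ and the number $\deg(v)$ of active clauses containing each variable $v$.

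For $y\in[n]$ write $\lambda_y=\ln(en/y)$. We use two elementary facts. First, $y\lambda_y$ is increasing, so $e^{-y\lambda_y}\le1/n$. Second, $\lambda_y^2\le4\sqrt{n/y}$, so
\begin{equation}\label{eq:logsum}
\sum_{1\le y\le M}\lambda_y^2\le8\sqrt{nM}\qquad(0\le M\le n).
\end{equation}

\begin{lemma}\label{lem:stalls}
W.h.p.\ $\sum_Kt_K^2\le nk^{-36}$, where the sum is over all blocks.
\end{lemma}

\begin{proof}
Fix $s\ge1$ and $y\in[n]$, and let $j=\lceil k^{4s}(2ks+2\lambda_y)\rceil$. By \eqref{eq:patterns}, the expected number of unordered $y$-tuples of disjoint connected sets of $s$ clauses is at most
\[
\frac{(ne^{ks})^y}{y!}\le e^{y(\lambda_y+ks)}.
\]
Condition on the formula and apply Theorem~\ref{thm:block} to each tuple of thin sets. The probability that there are $y$ thin blocks of size $s$, each with more than $2sj$ stalls, is at most $e^{-y(\lambda_y+ks)}\le e^{-ksy}/n$. The sum of these bounds over $s$ and $y$ tends to zero.

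By Theorem~\ref{thm:small}, w.h.p.\ all blocks are thin. So w.h.p., for all $s$ and $y$, the $y$-th largest value of $t_K$ among the blocks of size $s$ is at most $2sj\le k^{6s}\lambda_y$. The same theorem bounds the number of these blocks, and \eqref{eq:logsum} gives
\[
\sum_Kt_K^2\le\sum_{s\ge1}k^{12s}\cdot8n\,k^{-99s/2}\le nk^{-36}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:deg}
W.h.p.\ $\sum_v\deg(v)^2\le8k^{12}n$.
\end{lemma}

\begin{proof}
Fix $y\in[n]$ and let $r=\lceil k^5y\lambda_y\rceil$. We bound the probability that $\cE$ holds and some set $Y$ of $y$ variables meets $r$ active clauses. Choose $Y$, the clauses, and one position of each clause to carry a variable of $Y$. By Lemma~\ref{lem:key}, the probability is at most
\[
\binom ny\binom mr\Big(\frac{ky}{n}\Big)^r(4k^32^{-k})^r
\le e^{y\lambda_y}\Big(\frac{4e\rho k^3y}{r}\Big)^r\le e^{y\lambda_y-r}\le n^{-2}.
\]
So w.h.p., for every $y$, any $y$ variables meet fewer than $k^5y\lambda_y$ active clauses. A clause contains at most $k$ of these variables, so the $y$-th largest degree is at most $k^6\lambda_y$. Now apply \eqref{eq:logsum}.
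\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B$ be the total number of times that a clause changes from satisfied to violated during the execution, which is still limited to $N$ iterations. A stall that flips $v$ contributes at most $\deg(v)$ to $B$. Different blocks have no variable in common. By the Cauchy--Schwarz inequality and Lemmas~\ref{lem:stalls} and~\ref{lem:deg}, w.h.p.
\begin{equation}\label{eq:B}
B\le\sum_Kt_K\max_{v\text{ in }K}\deg(v)\le\Big(\sum_Kt_K^2\Big)^{1/2}\Big(\sum_v\deg(v)^2\Big)^{1/2}\le nk^{-11}.
\end{equation}

The number of clauses violated by $x^0$ is binomial with mean $m2^{-k}=\rho n/k$, so w.h.p.\ it equals $\rho n/k+o(n)$. Every iteration satisfies at least one violated clause. Hence the number of iterations performed is at most
\[
\frac{\rho n}{k}+nk^{-11}+o(n),
\]
which is less than $N$ by \eqref{eq:density}. The algorithm therefore stops before reaching the limit, and so it has found a satisfying assignment. The asymptotic value of the number of iterations follows from \eqref{eq:B} by the calculation in Appendix~\ref{app:time}.
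\end{proof}

\appendix
\bigskip
\noindent{\LARGE\textbf{Appendix}}

\section{Assignments near the starting point have many free variables}\label{app:free}

We prove Lemma~\ref{lem:free}. Fix an assignment. A clause contributes to the break count of a given variable with probability $k2^{-k}/n$, and it contributes to at most one break count. The break counts are therefore the loads in a balls-and-bins experiment with $m$ independent balls, where one extra bin collects the clauses that contribute to none. The expected number of free variables is
\[
n\Big(1-\frac{k2^{-k}}{n}\Big)^m=(1+o(1))\,ne^{-\rho}\ge(1-o(1))\,\frac{n\ln^3k}{k}.
\]
The indicators of empty bins are negatively associated, so their sum obeys the Chernoff bounds~\cite{DR}. The probability that fewer than $n\ln^3k/(2k)$ variables are free is thus at most $\exp(-n\ln^3k/(9k))$. At most $(en/N)^N\le\exp(n\ln^2k/k)$ assignments lie within distance $N$ of $x^0$, and a union bound proves the lemma.

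\section{The number of iterations}\label{app:time}

Let $\tau\le N$ be the number of iterations, and let $x^t$ be the assignment after $t$ of them. Call a clause \emph{untouched} at time $t$ if it is violated by all of $x^0,\dots,x^t$, and let $W_t$ be the number of such clauses. By Section~\ref{sec:time}, w.h.p.
\[
W_0=\rho n/k+o(n),\qquad W_\tau=0,\qquad B\le nk^{-11}.
\]

Use the simulation from the proof of Lemma~\ref{lem:key} with $\Pi=\emptyset$. All positions of an untouched clause are hidden. So an iteration that selects an untouched clause flips a new variable. All but at most $B$ iterations are of this kind.

When a new variable is flipped, each untouched clause other than the selected one becomes satisfied independently with probability
\[
1-\Big(1-\frac1{n-i}\Big)^k=\frac kn\Big(1+O\big(\tfrac{\ln k}{k}\big)\Big),
\]
where $i\le N$ is the number of distinct variables flipped before. Flipping an old variable satisfies no untouched clause. The number of clauses lost in this way has conditional variance at most $2km/n$, which is bounded for fixed $k$. By Doob's inequality, the accumulated deviations from the conditional means are w.h.p.\ $o(n)$, uniformly in $t$. Since $kW_t/n=O(\ln k)$, we obtain for all $t\le\tau$
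\[
W_t=\frac{\rho n}{k}-t-\frac kn\sum_{i<t}W_i+E_t,\qquad
|E_t|\le O(B\ln k)+O\Big(\frac{N\ln^2k}{k}\Big)+o(n)=O\Big(\frac{n\ln^3k}{k^2}\Big).
\]

Without the error term, this recursion has the solution $z_t=\frac nk\big((1+\rho)(1-k/n)^t-1\big)$. The sums $S_t=\sum_{i<t}(W_i-z_i)$ satisfy $S_{t+1}=(1-k/n)S_t+E_t$, so $|S_t|\le\frac nk\max_i|E_i|$. It follows that
\[
|W_t-z_t|=\Big|E_t-\frac knS_t\Big|\le2\max_i|E_i|.
\]
At $t=\tau$ this reads $(1+\rho)(1-k/n)^\tau=1+O(\ln^3k/k)$. Taking logarithms gives $\tau=\frac nk\big(\ln(1+\rho)+O(\ln^3k/k)\big)$, as stated in Theorem~\ref{thm:main}.

\end{document}
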